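\documentclass[a4paper]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\calL}{\mathcal L}
\newcommand{\En}{\mathcal E}
\newcommand{\Sch}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ue}{\mathbf e}
\newcommand{\dd}{\,d}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf 1}
\newcommand{\sloc}{\mathrm{sloc}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\begin{document}

\title{Sharp spectral multiplier theorems on filiform and free nilpotent groups}
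\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a stratified group of dimension $d$ whose Lie algebra has an abelian ideal of codimension one, for instance a model filiform group of any step. We prove that a scale-invariant local $H^s$ condition gives the weak type $(1,1)$ estimate for functions of a sub-Laplacian on $G$ if and only if $s>d/2$. This extends the theorem of Han and Yang on the Engel group and answers their endpoint question. The estimate at $s=d/2$ fails, in fact, on every stratified group. We also show that $d/2$ is not the Mihlin--H\"ormander threshold in general. The threshold is exactly $3$ on the five-dimensional Cartan group, and exactly $6$ on the ten-dimensional free two-step group with four generators.
\end{abstract}

\section{Introduction and main results}\label{Sec1}

A bounded function $F$ of a nonnegative self-adjoint operator $\calL$ is bounded on $L^2$. The multiplier problem asks how smooth $F$ must be for $F(\calL)$ to act on the other Lebesgue spaces. We measure smoothness by
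\[
\norm F_{H^s,\sloc}=\sup_{r>0}\norm{\chi\,F(r\cdot)}_{H^s(\R)},\qquad 0\ne\chi\in C_c^\infty((0,\infty)),
\]
and study the estimates
\begin{align}
\norm{F(\calL)}_{L^1\to L^{1,\infty}}&\le C\norm F_{H^s,\sloc},\label{weak}\\
\norm{F(\calL)}_{L^p\to L^p}&\le C_p\norm F_{H^s,\sloc}\qquad\text{for all }1<p<\infty,\label{strong}
\end{align}
where $F$ ranges over the bounded Borel functions. For the Laplacian on $\R^d$, both hold when $s>d/2$ \cite{Hor}.

Let $G$ be a stratified group with Lie algebra $\fg=V_1\oplus\dots\oplus V_r$. Let $\calL=-\sum_jX_j^2$, where the left-invariant fields $X_j$ form a basis of $V_1$, which we declare orthonormal. Put $d=\dim\fg$ and $Q=\sum_jj\dim V_j$, and let $\varsigma(\calL)$ be the infimum of the $s\ge0$ for which \eqref{strong} holds. Then
\begin{equation}\label{general}
\frac d2\le\varsigma(\calL)\le\frac Q2 .
\end{equation}
The upper bound is due to Christ and to Mauceri and Meda \cite{Chr,MauMed}, and the lower bound to Martini, M\"uller and Nicolussi Golo \cite[Theorem 1.1]{MMN}.

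Hebisch \cite{Heb} and M\"uller and Stein \cite{MS} discovered that $\varsigma(\calL)=d/2$ on Heisenberg groups. The same value was later found on M\'etivier and Heisenberg--Reiter groups \cite{MarJ,MarHR}, on the free two-step group $N_{3,2}$ \cite{MMfree}, and on all two-step groups with $d\le7$ or $\dim V_2\le2$ \cite{MMnew}. In step two one always has $\varsigma(\calL)<Q/2$ \cite{MMtop}. To our knowledge, the only sharp result on a group of higher step is the recent theorem of Han and Yang \cite{HY}. They prove \eqref{weak} and \eqref{strong} for $s>2=d/2$ on the Engel group, through a detailed spectral analysis of quartic double wells. They ask whether \eqref{weak} holds at $s=2$. They also record as open the older question whether $\varsigma(\calL)=d/2$ on all stratified groups, or even on all two-step groups; see also \cite{MarHR,MMnew,MMfio}.

We extend their theorem to groups of every step, and we answer these questions in the negative.

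\begin{theorem}\label{ThmA}
Suppose that $\fg$ has an abelian ideal of codimension one. Then \eqref{weak} holds if and only if $s>d/2$. For these $s$ the estimate \eqref{strong} holds as well, and $\varsigma(\calL)=d/2$.
\end{theorem}

The main examples are the model filiform groups, with basis $X,Y_0,\dots,Y_{d-2}$ and nonzero brackets $[X,Y_j]=Y_{j+1}$, $0\le j<d-2$. They have step $d-1$ and $Q=1+d(d-1)/2$, so the order of smoothness drops from quadratic to linear in $d$. The Engel group is the case $d=4$. The necessity of $s>d/2$ does not depend on the algebraic hypothesis.

\begin{theorem}\label{ThmB}
For every sub-Laplacian on every stratified group, \eqref{weak} fails at $s=d/2$.
\end{theorem}

Write $N_{n,r}$ for the free nilpotent group of step $r$ on $n$ generators. All its sub-Laplacians are equivalent under automorphisms. The \emph{Cartan group} is $N_{2,3}$.

\begin{theorem}\label{ThmC}
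On the Cartan group, where $d=5$ and $Q=10$, one has $\varsigma(\calL)=3$. On $N_{4,2}$, where $d=10$ and $Q=16$, one has $\varsigma(\calL)=6$. In both cases \eqref{weak} and \eqref{strong} hold for $s>\varsigma(\calL)$.
\end{theorem}

Thus both inequalities in \eqref{general} can be strict, already in step two. The Cartan group is the smallest example.

\begin{corollary}\label{CorD}
If $d\le5$, then $\varsigma(\calL)=d/2$, unless $G$ is the Cartan group.
\end{corollary}

All the positive statements come from the following bound. Here $F(\calL)f=f*K_F$, and $|g|$ is the control distance from the identity.

\begin{theorem}\label{ThmE}
Let $d_*=d$ for the groups of Theorem~\ref{ThmA}, let $d_*=6$ for the Cartan group, and let $d_*=d+2\lfloor(n-1)^2/8\rfloor$ for $N_{n,2}$. For every $s>d_*/2$ and every compact interval $J\subset(0,\infty)$ there are $\delta,C>0$ such that
\begin{equation}\label{kernel}
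\norm{(1+|g|)^\delta K_F}_1\le C\norm F_{H^s},\qquad F\in C_c^\infty(J).
\end{equation}
\end{theorem}

We do not decide whether the bound for $N_{n,2}$ is sharp when $n\ge5$, or whether \eqref{weak} holds at $s=\varsigma(\calL)$ on the two groups of Theorem~\ref{ThmC}.

The proof of Theorem~\ref{ThmE} uses no information on individual eigenvalues. We write $K_F$ as a superposition of waves and take a Fourier transform along an abelian ideal. If waves with frequencies in $\Omega$ stay in a set $\Sigma\subset G$ up to time $R$, their contribution to $\norm{K_F}_1$ is governed by $(|\Omega||\Sigma|)^{1/2}$. In Theorem~\ref{ThmA} the reduced operators are $-\partial_x^2+|P(x)|^2$, with $P$ a polynomial. A polynomial that is large at scale $\varrho$ creates a barrier on each side of the origin, wherever its wells lie. Inside the barriers, a coordinate of degree $j+1$ moves at speed $O(\varrho^j)$, while the dual frequency has size about $\varrho^{-j}$. These powers cancel, and $|\Omega||\Sigma|$ is about $\varrho R^{d-1}\le R^d$.

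On the Cartan group a wave can travel along a channel between the barriers, and the direction of the channel turns with the frequency. Frequencies of unit size then fill a volume $R^6$ instead of $R^5$. A similar effect occurs on $N_{4,2}$ near the cone of degenerate skew-symmetric forms. Section~\ref{Sec4} shows that these losses really occur.

Several ingredients come from earlier work. The anisotropic dyadic decomposition and the averaging over dilations in Lemma~\ref{LemPl} follow \cite{HY}. Estimating each frequency piece in its own spatial region, with an angular decomposition near a curved cone, is an idea of \cite{MMnew}, and limited spatial spreading of such pieces is exploited in \cite{MMfio,Nie}. The use of differences of left- and right-invariant fields belongs to the method of \cite{Heb,MarJ}. Wave packets built from quartic oscillators were used in \cite{CL,Ben} to study propagation along abnormal curves. For endpoint counterexamples with random signs on $\R^d$, see \cite{Sla}.

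Section~\ref{Sec2} reduces \eqref{kernel} to a volume estimate, which is verified in Section~\ref{Sec3}. Sections~\ref{Sec4} and~\ref{Sec5} contain the lower bounds and the proof of Theorem~\ref{ThmB}. The remaining statements are deduced in Section~\ref{Sec6}.

\section{Fourier reduction and confinement of waves}\label{Sec2}

We write $\nabla=(X_j)_j$ and $\br v=1+|v|$. The dilations are $\delta_r$, and $p_\tau$ is the kernel of $e^{-\tau\calL}$. Constants $c,C>0$ may vary between occurrences. We use three standard facts about stratified groups.
\begin{itemize}
\item The map $F\mapsto K_F$ is continuous from $\Sch([0,\infty))$ to $\Sch(G)$ \cite{Hul,MRT}.
\item The kernel of $\cos(t\sqrt\calL)$ is supported in $\{|g|\le|t|\}$ \cite{CM}.
\item One has $\norm{K_F}_2^2=c\int_0^\infty|F(E)|^2E^{Q/2-1}\dd E$, and $\calL$ has absolutely continuous spectrum \cite{Chr}.
\end{itemize}

\subsection{A localized Plancherel estimate}

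Assume that $\fa$ is an abelian ideal containing $[\fg,\fg]$. Let $\mathfrak v$ be the orthogonal complement of $\fa\cap V_1$ in $V_1$, and use the coordinates
\[
(x,y)=\exp(y)\exp(x),\qquad x\in\mathfrak v,\quad y\in\fa .
\]
Haar measure is $dx\,dy$, and translations in $y$ are left translations. Let $\widehat u(x,\eta)$ be the Fourier transform in $y$. Every Fourier multiplier $\theta(D_y)$ commutes with the left-invariant fields and with functions of $\calL$. Call a Borel set $\Omega\subset\fa^*$ \emph{star-shaped} if $\delta_r\Omega\subset\Omega$ for $0<r\le1$.

\begin{lemma}\label{LemPl}
If $\Omega$ is star-shaped and $F\in C_c^\infty(J)$, then
$\norm{\ind_\Omega(D_y)K_F}_2\le C_J|\Omega|^{1/2}\norm F_2$.
\end{lemma}
\begin{proof}
Choose $\psi_1\in C_c^\infty((0,\infty))$ equal to one on $r^{-2}J$ for all $r\in[1,2]$. Let $\nu$ be the spectral measure of $\calL$ associated with the vector $\ind_\Omega(D_y)K_{\psi_1}$. Its mass is $O(|\Omega|)$, because $\widehat K_{\psi_1}$ is a Schwartz function. For $1\le r\le2$, homogeneity gives
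\[
\norm{\ind_\Omega(D_y)K_F}_2^2\le\norm{\ind_{\delta_r\Omega}(D_y)K_F}_2^2
=r^Q\norm{\ind_\Omega(D_y)K_{F(r^2\cdot)}}_2^2=r^Q\int|F(r^2E)|^2\dd\nu(E).
\]
Integrate in $r$ and use $\int_1^2|F(r^2E)|^2\dd r\le C_J\norm F_2^2$.
\end{proof}

\subsection{Energy estimates and a volume criterion}

Fix $\psi\in C_c^\infty((0,\infty))$ equal to one on $J$, and set
\[
U(t)=e^{it\sqrt{1+\calL}}K_\psi .
\]
The Schwartz seminorms of $U(t)$ and $\partial_tU(t)$ grow at most polynomially in $t$. If $\psi_2$ is a cutoff equal to one on $\supp\psi$, then $U=K_{\psi_2}*U*K_{\psi_2}$. Young's inequality therefore gives
\begin{equation}\label{unif}
\sup_{t\in\R}\bigl(\norm{AU(t)}_2+\norm{A\partial_tU(t)}_2\bigr)<\infty
\end{equation}
for every product $A$ of left- and right-invariant vector fields.

Each $u=\theta(D_y)U$ solves $\partial_t^2u+(1+\calL)u=0$. Its energy density
\[
\En[u]=|\partial_tu|^2+|\nabla u|^2+|u|^2
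\]
satisfies $\partial_t\En[u]=2\Re\sum_jX_j(\overline{\partial_tu}\,X_ju)$. Hence the total energy is conserved, and
\begin{equation}\label{energy}
\frac d{dt}\int\omega\,\En[u]\dd g\le\int(\partial_t\omega+|\nabla\omega|)\,\En[u]\dd g
\end{equation}
for bounded smooth real weights $\omega$ with polynomially bounded first derivatives. Negative times are treated by reversing $t$. We also put $\En_\eta=|\widehat{\partial_tU}|^2+|\widehat{\nabla U}|^2+|\widehat U|^2$, a function of $(t,x)$ for each $\eta$. Then
\begin{equation}\label{fibre}
\int\En[\theta(D_y)U](t,x,y)\dd y=c\int|\theta(\eta)|^2\En_\eta(t,x)\dd\eta .
\end{equation}

Fix $0<\epsilon<1/2$. Let $R\ge1$ range over the powers of two, and let $T$ be the largest power of two not exceeding $R^\epsilon$. A quantity is \emph{negligible} if it is $O_N(R^{-N})$ for every $N$, uniformly in any auxiliary indices. We write $A\lessapprox B$ if $A\le C_\epsilon T^MB$, with $M$ depending only on $G$. In particular $\log R\lessapprox1$.

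A \emph{symbol} is a smooth function $\theta$ on $\fa^*$, depending on $R$, which is uniformly bounded and each of whose derivatives is bounded by a power of $R$. We say that $\theta$ is \emph{confined} to $S\subset G$ if
\[
\sup_{|t|\le R}\int_{G\setminus S}\En[\theta(D_y)U](t)\dd g\quad\text{is negligible.}
\]
For $|t|\le R$, every moment of the energy density is bounded by a power of $R$. By Cauchy--Schwarz, the integral thus stays negligible when a weight $(1+|g|)^N$ is inserted. It follows that $\norm{\theta(D_y)U(t)}_{L^1(G\setminus S)}$ is negligible too. Confinement to $S$ is preserved by sums of $O(R^C)$ symbols.

Suppose that $y$ is split into blocks $y_j$. A \emph{bump of sizes $(\ell_j)$} is a symbol of the form $\theta_0\bigl(((\eta_j-\eta_j^0)/\ell_j)_j\bigr)$, with $\theta_0$ in a fixed bounded subset of $C_c^\infty$. Its inverse Fourier transform is bounded in $L^1$, and has negligible $L^1$ norm outside $\{|y_j|\le T/\ell_j\text{ for all }j\}$. Since $U(0)$, $\partial_tU(0)$ and $\nabla U(0)$ are fixed Schwartz functions, the energy of $\theta(D_y)U$ at time zero is negligible outside
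\[
S_0=\{|x|\le T,\ |y_j|\le T+T/\ell_j\text{ for all }j\}.
\]

\begin{lemma}\label{LemProp}
Let $\theta$ be a bump confined to $S$, and let $\phi$ be a real polynomial on $G$ of bounded degree and with bounded coefficients. Suppose that $v\ge1$, that $|\nabla\phi|\le v$ on $S$, and that $|\phi|\le Rv$ on $S_0$. Then $\theta$ is confined to $S\cap\{|\phi|\le3Rv\}$. In particular, every bump is confined to $\{|x|\le CR\}$.
\end{lemma}
\begin{proof}
Let $\iota$ be smooth and nondecreasing, with $\iota=0$ on $(-\infty,1]$ and $\iota=1$ on $[2,\infty)$. Apply \eqref{energy} with $\omega=\iota((\pm\phi-vt)/(Rv))$. The factor $\partial_t\omega+|\nabla\omega|$ is nonpositive on $S$, and at most $C(1+|g|)^C$ elsewhere. At time zero, $\omega$ vanishes on $S_0$. So $\int\omega\,\En[\theta(D_y)U]$ is negligible for $0\le t\le R$. For these times, $\omega=1$ wherever $\pm\phi\ge3Rv$. For the last assertion take $S=G$ and $\phi=x_i$.
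\end{proof}

\begin{proposition}\label{PropVol}
Suppose that for all $\epsilon$ and $R$ there is a family of $\lessapprox1$ symbols $\theta_k$ whose sum is one on $\{|\eta|\le T\}$. Suppose that each $\theta_k$ is supported in a star-shaped set $\Omega_k$ and confined to a set $\Sigma_k$, where
\[
|\Omega_k|\,|\Sigma_k|\lessapprox R^{d_*}.
\]
Then \eqref{kernel} holds for every $s>d_*/2$, with some $\delta>0$.
\end{proposition}
\begin{proof}
Write $F(E)=m(\sqrt{1+E})$ with $\supp m\subset(1,\infty)$. Decompose $m=\sum_Rm_R$ by restricting $\widehat m$ to $R/2<|t|\le R$, or to $|t|\le1$ when $R=1$. Then $\norm{m_R}_2\lesssim R^{-s}\norm F_{H^s}$, and $K_F=\sum_RK^R$, where
\[
K^R=\frac1{2\pi}\int_{-R}^R\widehat m_R(t)U(t)\dd t
\]
is the kernel of the multiplier $\psi(E)m_R(\sqrt{1+E})$. Cauchy--Schwarz on $\Sigma_k$, Lemma~\ref{LemPl} and confinement give
\[
\norm{\theta_k(D_y)K^R}_1\lesssim\bigl(|\Omega_k|^{1/2}|\Sigma_k|^{1/2}+1\bigr)\norm{m_R}_2 .
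\]
The wave associated with $1-\sum_k\theta_k$ has negligible energy at time zero, hence at all times. This remainder is therefore confined to the empty set, and $\norm{K^R}_1\lessapprox R^{d_*/2}\norm{m_R}_2$. We also have $\norm{(1+|g|)K^R}_1\lesssim R^{M'}\norm{m_R}_2$, with $M'$ independent of $\epsilon$. By H\"older's inequality,
\[
\norm{(1+|g|)^\delta K^R}_1\lesssim R^{d_*/2+M\epsilon+M'\delta-s}\norm F_{H^s}.
\]
This is summable in $R$ when $\epsilon$ and $\delta$ are small.
\end{proof}

\section{Weighted kernel estimates}\label{Sec3}

We prove Theorem~\ref{ThmE} by checking the hypothesis of Proposition~\ref{PropVol} in each of the three cases. Fix an even $\varphi\in C_c^\infty((-2,2))$ equal to one on $[-1,1]$.

\subsection{Polynomial barriers and ideals of codimension one}

\begin{lemma}\label{LemBar}
Let $\varrho\ge1$, and let $P:\R\to\R^m$ be a polynomial of degree at most $n$ such that some coefficient of $P(\varrho\,\cdot)$ has norm at least $cT$. Let $u$ be a smooth function of $t$, with values in $\Sch(\R)$, solving $u_{tt}-u_{xx}+(1+|P|^2)u=0$. Put $\En=|u_t|^2+|u_x|^2+(1+|P|^2)|u|^2$. Then, for $|t|\le R$ and every $N$,
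\[
\int_{|x|>2\varrho}\En(t)\dd x\le\int_{|x|>\varrho}\En(0)\dd x
+C_{N,n,m,c}\,T^{-2N}\int_{-R}^R\int_\R|P|^{2N}\En\dd x\dd t' .
\]
\end{lemma}
\begin{proof}
Let $q=P(\varrho\,\cdot)$, and let $\norm q$ be the largest norm of a coefficient of $q$. All norms on polynomials of degree at most $n$ are equivalent. So the maximum of $|q|$ on each of $[1,2]$ and $[-2,-1]$ is comparable with $\norm q$, while $|q'|\lesssim\norm q$ on $[-2,2]$. Hence each of $[\varrho,2\varrho]$ and $[-2\varrho,-\varrho]$ contains an interval of length $\gtrsim\varrho$ on which $|P|\gtrsim T$.

Choose $0\le\omega\le1$ with $\omega=0$ on $[-\varrho,\varrho]$ and $\omega=1$ outside $[-2\varrho,2\varrho]$, such that $\omega'=O(1)$ is supported in these two intervals. Then $|\omega'|\lesssim T^{-2N}|P|^{2N}$. As in \eqref{energy}, $|\frac d{dt}\int\omega\En|\le\int|\omega'|\En$, and it remains to integrate in time.
\end{proof}

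\begin{proof}[Proof of Theorem~\ref{ThmE} for ideals of codimension one]
The ideal $\fa$ contains $[\fg,\fg]$, because $\fg/\fa$ is abelian. Choose an orthonormal basis $X,Y_1,\dots,Y_m$ of $V_1$ with $Y_k\in\fa$. Let $n+1$ be the step, and put $\fa_j=\fa\cap V_{j+1}$. Since $\fa$ is abelian, $\fa_j=(\ad X)^j\fa_0$. With $y=(y_0,\dots,y_n)$ and $y_j\in\fa_j$,
\begin{equation}\label{fields}
X=\partial_x,\qquad Y_k=\sum_{j=0}^n\frac{x^j}{j!}\bigl((\ad X)^jY_k\bigr)\cdot\partial_{y_j}.
\end{equation}
The Fourier transform turns $(Y_k)_k$ into multiplication by $iP_\eta(x)$, where $P_\eta$ is a polynomial with values in $\R^m$. Its coefficient of order $j$ has norm comparable with $|\eta_j|$, because $(\ad X)^j$ maps $\fa_0$ onto $\fa_j$.

For dyadic $\varrho\in[T,R]$, put $\ell_j=T(T/\varrho)^j$ and $\Theta_\varrho=\prod_{j=0}^n\varphi(|\eta_j|/\ell_j)$. Define
\begin{equation}\label{tele}
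\theta_\varrho=\Theta_\varrho-\Theta_{2\varrho}\quad(\varrho<R),\qquad\theta_R=\Theta_R .
\end{equation}
These are bumps of sizes $(\ell_j)$, supported in $\Omega_\varrho=\{|\eta_j|\le2\ell_j\text{ for all }j\}$. Their sum $\Theta_T$ is one for $|\eta|\le T$.

Let $\varrho<R$ and $\eta\in\supp\theta_\varrho$. Then $|\eta_j|\ge2^{-j}\ell_j$ for some $j\ge1$, so $\varrho^j|\eta_j|\gtrsim T$. Apply Lemma~\ref{LemBar} to $\widehat U(t,x,\eta)$ and integrate against $|\theta_\varrho|^2d\eta$. The first term on the right is negligible, because $\varrho\ge T$. The second is $O(RT^{-2N})$ by Plancherel's theorem and \eqref{unif}. By \eqref{fibre}, $\theta_\varrho$ is confined to $\{|x|\le C\varrho\}$. For $\varrho=R$ the same conclusion is part of Lemma~\ref{LemProp}.

Let $\phi$ be a coordinate of $y_j$. By \eqref{fields}, $|\nabla\phi|\lesssim\varrho^j$ where $|x|\le C\varrho$, and $|\phi|\lesssim T+\varrho^j\lesssim R\varrho^j$ on $S_0$. Lemma~\ref{LemProp} confines $\theta_\varrho$ to
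\[
\Sigma_\varrho=\{|x|\le C\varrho,\ |y_j|\le CR\varrho^j\text{ for all }j\}.
\]
Finally,
\[
|\Omega_\varrho||\Sigma_\varrho|\lesssim\varrho\prod_j(\ell_jR\varrho^j)^{\dim\fa_j}\lessapprox\varrho R^{d-1}\le R^d.\qedhere
\]
\end{proof}

\subsection{The Cartan group}

The nonzero brackets are $[X_1,X_2]=Z$ and $[X_j,Z]=W_j$, $j=1,2$. Take $\fa=[\fg,\fg]$, $y=(z,w)\in\R\times\R^2$ and $\eta=(\zeta,\lambda)$. Then
\[
X_1=\partial_{x_1}-x_2\bigl(\tfrac12\partial_z+\tfrac13x\cdot\partial_w\bigr),\qquad
X_2=\partial_{x_2}+x_1\bigl(\tfrac12\partial_z+\tfrac13x\cdot\partial_w\bigr).
\]
The rotations $(x,z,w)\mapsto(Ox,z,Ow)$, $O\in SO(2)$, are automorphisms that act orthogonally on $V_1$. The polynomials
\[
\phi_1=z+\tfrac12x_1x_2,\qquad\phi_2=w_1+\tfrac16x_1^2x_2,\qquad\phi_3=w_2+\tfrac13x_1x_2^2
\]
satisfy
\begin{equation}\label{phis}
X_1\phi_i=0,\qquad X_2\phi_1=x_1,\qquad X_2\phi_2=\tfrac12x_1^2,\qquad X_2\phi_3=x_1x_2 .
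\end{equation}

\begin{proof}[Proof of Theorem~\ref{ThmE} for the Cartan group]
For dyadic $\varrho\in[T,R]$, put $\ell=T^3/\varrho^2$ and $\Theta_\varrho=\varphi(\zeta/T)\varphi(|\lambda|/\ell)$. Define $\theta_\varrho$ by \eqref{tele}. It is supported in $\Omega_\varrho=\{|\zeta|\le2T,\ |\lambda|\le2\ell\}$, and $|\Omega_\varrho|\lessapprox\varrho^{-4}$. For a unit vector $\ue\in\R^2$ let
\[
B_\ue=\{|x\cdot\ue|\le C\varrho,\ |x|\le CR,\ |z|\le CR\varrho,\ |w\cdot\ue|\le CR\varrho^2,\ |w|\le CR^2\varrho\}.
\]
This set has measure $O(R^5\varrho^5)$. If $|\ue'-\ue|\le\varrho/R$, then $B_{\ue'}$ is contained in $B_\ue$ with $C$ doubled. So $\Sigma_\varrho=\bigcup_\ue B_\ue$ has measure $O(R^6\varrho^4)$, and it suffices to confine $\theta_\varrho$ to $\Sigma_\varrho$.

By a smooth partition of unity in $\lambda$, split $\theta_\varrho$ into $O(R^2)$ bumps of sizes $(T,\ell/R)$. We claim that each such bump $\theta$ is confined to
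\[
S=\{|x|\le CR,\ |x\cdot\ue|\le C'\varrho\}
\]
for some $\ue$. For $\varrho=R$ this follows from Lemma~\ref{LemProp}. If $\varrho<R$, then $|\lambda|\ge\ell/4$ on $\supp\theta$, so $\lambda/|\lambda|$ stays within $O(1/R)$ of a fixed $\ue$.

Fix $\eta\in\supp\theta$, and rotate so that $\lambda=(|\lambda|,0)$. Multiply $\widehat U$ by $\exp(-i\zeta x_1x_2/2-i|\lambda|x_1^2x_2/6)$ and take the Fourier transform in $x_2$, with dual variable $\xi$. The two horizontal fields become $\partial_{x_1}$ and $iP(x_1)$, where
\[
P(x_1)=\xi+\zeta x_1+\tfrac12|\lambda|x_1^2,\qquad\varrho^2|\lambda|\gtrsim T .
\]
Apply Lemma~\ref{LemBar}, integrate in $\xi$, and undo these unitary transformations. This gives
\[
\int_{|x\cdot\lambda|>2\varrho|\lambda|}\En_\eta(t)\dd x\le\int_{|x|>\varrho}\En_\eta(0)\dd x
+C_NT^{-2N}\sum_A\sum_{j=0}^1\int_{-R}^R\norm[\big]{\widehat{A\partial_t^jU}(t',\cdot,\eta)}_2^2\dd t',
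\]
where $A$ runs over the words of length at most $N+1$ in $X_1,X_2$. If $C'$ is large, the domain on the left contains $\{|x|\le CR,\ |x\cdot\ue|>C'\varrho\}$ for all $\eta\in\supp\theta$. Integrate against $|\theta|^2d\eta$. The claim follows from \eqref{unif}, \eqref{fibre} and the last assertion of Lemma~\ref{LemProp}.

Now rotate so that $\ue=(1,0)$. On $S_0$ we have $|\phi_1|\lesssim T^2\le R\varrho$ and $|\phi_2|+|\phi_3|\lesssim R\varrho^2$. By \eqref{phis}, Lemma~\ref{LemProp} applies to $\phi_1,\phi_2,\phi_3$ with $v$ comparable to $\varrho$, $\varrho^2$ and $R\varrho$, respectively. It confines $\theta$ to $B_\ue$, provided the constant in $B_\ue$ is large enough.
\end{proof}

\subsection{Free two-step groups}

On $N_{n,2}$ take $\fa=V_2$. We regard $y=z$ and $\eta=\mu$ as skew-symmetric $n\times n$ matrices, paired by $\sum_{i<j}\mu_{ij}z_{ij}$. With $\partial_{ij}=-\partial_{ji}=\partial/\partial z_{ij}$ for $i<j$, the left- and right-invariant horizontal fields are
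\[
\partial_{x_j}\pm\frac12\sum_{i\ne j}x_i\partial_{ij}.
\]
The group $O(n)$ acts by the automorphisms $(x,z)\mapsto(Ox,OzO^{-1})$, and on frequencies by $\mu\mapsto O\mu O^{-1}$.

\begin{proof}[Proof of Theorem~\ref{ThmE} for $N_{n,2}$]
After Fourier transformation, the difference of the two fields above is multiplication by $-i(\mu x)_j$. Hence \eqref{unif} gives
\begin{equation}\label{mux}
\sup_t\iint|\mu x|^{2N}\En_\mu(t,x)\dd x\dd\mu<\infty\qquad\text{for every }N.
\end{equation}
Take a partition of unity by nonnegative bumps of size $1/R$, centered at the points $\mu^0$ of a lattice. Keep those with $\norm{\mu^0}\le C_0T$, where $C_0$ is so large that their sum is one for $|\mu|\le T$. On the support of such a bump, $|\mu x-\mu^0x|\lesssim1$ when $|x|\le CR$. By \eqref{mux}, \eqref{fibre} and Lemma~\ref{LemProp}, the bump is confined to $\{|x|\le CR,\ |\mu^0x|\le C'T\}$.

Let $b_1\ge\dots\ge b_n$ be the singular values of $\mu^0$. Let $\varrho_i$ be the largest dyadic number in $[1,R]$ with $\varrho_ib_i\le C_0T$, and put $\Delta=\operatorname{diag}(\varrho_i)$. Since $\mu^0$ is skew-symmetric,
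\begin{equation}\label{order}
1\le\varrho_1=\varrho_2\le\varrho_3=\varrho_4\le\dots\le R,\qquad\varrho_n=R\ \text{ if $n$ is odd}.
\end{equation}
Rotate so that $|\mu^0x|^2=\sum_ib_i^2x_i^2$. The bump is then confined to $\{|x_i|\le C\varrho_i\text{ for all }i\}$. For $i<j$, the polynomial $\phi=z_{ij}+x_ix_j/2$ has $|\nabla\phi|=|x_i|$, and $|\phi|\lesssim TR$ on $S_0$. Apply Lemma~\ref{LemProp} with $v=CT\varrho_i$. We find that the bump is confined to $B$ and supported in $B'$, where
\[
B=\{|\Delta^{-1}x|\le C,\ \norm{\Delta^{-1}z}\le CTR\},\qquad B'=\{\norm{\Delta\mu}\le CT\}.
\]
Let $\theta_\Delta$ be the sum of all the bumps with a given $\Delta$. There are $\lessapprox1$ such symbols. Each is confined to $\Sigma_\Delta=O(n)B$ and supported in the star-shaped set $\Omega_\Delta=O(n)B'$.

Put $\kappa=\prod_{i<j}\varrho_i/\varrho_j$. By skew-symmetry, $|B||B'|\lessapprox R^{d-n}\kappa\prod_i\varrho_i$. To pass to the rotated unions, let $\mathcal N$ be the set of matrices $e^A$ with $A$ skew-symmetric and $|A_{ij}|\le c\varrho_i/\varrho_j$ for $i<j$. Its Haar measure is $\gtrsim\kappa$. The matrices $\Delta^{-1}A\Delta$ are bounded, hence so are $\Delta^{-1}e^{\pm A}\Delta$ and their transposes. Thus $\mathcal NB\subset CB$ and $\mathcal NB'\subset CB'$. If $g\in\Sigma_\Delta$, it follows that $Og\in CB$ for all $O$ in a translate of $\mathcal N$. Fubini's theorem gives $\kappa|\Sigma_\Delta|\lesssim|B|$, and likewise $\kappa|\Omega_\Delta|\lesssim|B'|$. Therefore
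\[
|\Omega_\Delta||\Sigma_\Delta|\lessapprox R^{d-n}\kappa^{-1}\prod_i\varrho_i=R^{d-n}\prod_i\varrho_i^{2i-n}.
\]
In logarithmic variables, \eqref{order} is a simplex and the last expression is affine. At a vertex, $\varrho_i=1$ for $i\le2k$ and $\varrho_i=R$ for $i>2k$, for some $0\le k\le n/2$. The exponent of $R$ is then
\[
d-n+(n-2k)(2k+1)=d+2k(n-1-2k)\le d+2\lfloor(n-1)^2/8\rfloor.\qedhere
\]
\end{proof}

\section{Lower bounds beyond the topological dimension}\label{Sec4}

\subsection{Wave packets on the Cartan group}

For real parameters $\lambda>0$ and $\nu$, let $E_0(\lambda,\nu)$ be the lowest eigenvalue of
\[
-\partial_u^2+\bigl(\tfrac12\lambda u^2-\nu\bigr)^2,
\]
and let $h_{\lambda,\nu}>0$ be the normalized ground state. The eigenvalue is simple, and both $E_0$ and $h_{\lambda,\nu}\in\Sch(\R)$ depend smoothly on the parameters; see \cite{BBGL} for this family.

\begin{lemma}\label{LemCurv}
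There are a real polynomial $\Phi$ and a point $\omega_0=(\lambda_0,\nu_0)$ such that $\Lambda=\Phi\circ E_0$ satisfies $\partial_\nu\Lambda(\omega_0)=1$ and $\det\Lambda''(\omega_0)\ne0$.
\end{lemma}
\begin{proof}
For $\nu<0$ we have $\partial_\nu E_0=-2\int(\frac12\lambda u^2-\nu)h_{\lambda,\nu}^2\dd u<0$, and the potential equals $\nu^2+\lambda|\nu|u^2+\lambda^2u^4/4$. Dropping the quartic term gives a lower bound for $E_0$. Testing with the ground state of the resulting harmonic oscillator gives an upper bound. Together they yield
\[
E_0=\nu^2+\sqrt{\lambda|\nu|}+O(\lambda/|\nu|).
\]
For small $\lambda$, the equation $E_0=1$ therefore has a unique solution $\nu(\lambda)\in(-1,-1/2)$. It is smooth, and $1+\nu(\lambda)\sim\frac12\sqrt\lambda$ as $\lambda\to0$. So $\nu(\cdot)$ is not affine. Choose $\lambda_0$ with $\nu''(\lambda_0)\ne0$, and put $\nu_0=\nu(\lambda_0)$.

The vector $\mathbf t=(1,\nu'(\lambda_0))$ spans the kernel of $E_0'(\omega_0)$, and $E_0''(\mathbf t,\mathbf t)=-\nu''\partial_\nu E_0\ne0$ at $\omega_0$. Choose $\Phi$ with $\Phi'(1)=1/\partial_\nu E_0(\omega_0)$. The determinant of
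\[
\Lambda''(\omega_0)=\Phi'(1)E_0''+\Phi''(1)\,E_0'\otimes E_0'
\]
is a nonconstant affine function of $\Phi''(1)$, which we are free to choose.
\end{proof}

\begin{proposition}\label{PropCartan}
Let $\psi\in C_c^\infty((0,\infty))$ equal one near $1$, and put $F_R=\psi e^{iR\Phi}$. On the Cartan group, for $1\le p\le2$ and large $R$,
\[
\norm{F_R(\calL)}_{L^p\to L^p}\ge cR^{6/p-3}.
\]
Consequently $\varsigma(\calL)\ge3$.
\end{proposition}
\begin{proof}
\emph{Step 1: Eigenfunctions.} For $v\in\R$ put
\[
m=\exp\bigl(i[(\tfrac12\lambda v^2-\nu)x_2+\lambda v\phi_1+\lambda\phi_2]\bigr)\,h_{\lambda,\nu}(x_1+v).
\]
By \eqref{phis}, $X_1$ acts only on the last factor, and $X_2$ acts as multiplication by $i(\frac12\lambda(x_1+v)^2-\nu)$. Hence $\calL m=E_0m$. Let $\ue_\alpha=(\cos\alpha,\sin\alpha)$ and $\ue_\alpha^\perp=(-\sin\alpha,\cos\alpha)$. By rotation we obtain the bounded eigenfunctions
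\[
m_{\alpha,v,\lambda,\nu}=\exp\Bigl(i\bigl[(\lambda q(u,v)-\nu)\,x\cdot\ue_\alpha^\perp+\lambda vz+\lambda w\cdot\ue_\alpha\bigr]\Bigr)h_{\lambda,\nu}(u+v),\qquad u=x\cdot\ue_\alpha,
\]
where $q(u,v)=u^2/6+uv/2+v^2/2$ is positive definite.

Schwartz functions of $\calL$ act on $\Sch'(G)$ by transposition, and $F(\calL)m=F(E_0)m$ for each of these eigenfunctions. Indeed, differentiation in $\tau$ gives $e^{-\tau\calL}m=e^{-\tau E_0}m$, and $F(E)-F(E_0)e^{E_0-E}$ is $E-E_0$ times a Schwartz function on $[0,\infty)$.

\emph{Step 2: A test function.} Let $a$ be a smooth cutoff to a small neighborhood of $\omega_0$, with $a(\omega_0)=1$. Let $a_1\in C_c^\infty((-\frac12,\frac12))$ equal one near $0$. Set
\[
f=\int a(\lambda,\nu)a_1(v)a_1(\alpha)\,m_{\alpha,v,\lambda,\nu}\dd\alpha\dd v\dd\lambda\dd\nu .
\]
Integration by parts in $\nu$, together with the decay of $h_{\lambda,\nu}$, gives $|f|\lesssim\br x^{-N}$. Integrating the factor $e^{i\lambda vz}$ by parts in $v$ gives $|f|\lesssim(\br x^2/\br z)^N$. Integrating $e^{i\lambda\ue_\alpha\cdot w}$ by parts in the variable $\lambda\ue_\alpha\in\R^2$ gives $|f|\lesssim((\br x^3+\br z)/\br w)^N$. These bounds hold for every $N$, so their geometric means show that $f$ decays rapidly. Thus $f\in L^p$ for all $p$. By Step~1, $F_R(\calL)f$ is the same integral with the additional factor $e^{iR\Lambda(\lambda,\nu)}$.

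\emph{Step 3: Stationary phase.} Consider the points $g=(x,z,w)$ with
\[
x=Rr\,\ue_\gamma^\perp,\qquad z=Rz',\qquad w=Rw_1'\ue_\gamma+R^2w_2'\ue_\gamma^\perp,
\]
where $(\gamma,r,z',w_1',w_2')$ lies in a small fixed neighborhood of $(0,1,0,-\partial_\lambda\Lambda(\omega_0),0)$. They form a set of measure $cR^6$. Replace the integration variable $\alpha$ by $u=Rr\sin(\alpha-\gamma)$. Then
\[
x\cdot\ue_\alpha^\perp=Rr\cos(\alpha-\gamma),\qquad
w\cdot\ue_\alpha=Rw_1'\cos(\alpha-\gamma)+\frac{Rw_2'u}r,\qquad
d\alpha=\frac{du}{Rr\cos(\alpha-\gamma)}.
\]
On the support of the integrand the cosine is bounded below. Moreover $R(\cos(\alpha-\gamma)-1)$ and all its $u$-derivatives are $O(\br u^2/R)$. Absorbing the terms containing this quantity into the amplitude, we get
\begin{gather*}
F_R(\calL)f(g)=R^{-1}\int_{\R^4}e^{iR\Psi}A_R\dd u\dd v\dd\lambda\dd\nu,\\
\Psi=\Lambda(\lambda,\nu)-r\nu+\lambda\bigl[rq(u,v)+vz'+w_1'+uw_2'/r\bigr].
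\end{gather*}
The amplitudes $A_R$ are bounded in $\Sch(\R^4)$ and have fixed compact support in $(v,\lambda,\nu)$. On compact sets, $A_R=r^{-1}a(\lambda,\nu)a_1(v)h_{\lambda,\nu}(u+v)+O(1/R)$.

At the central parameter value, the critical point equations are $u=v=0$ and $\Lambda'(\lambda,\nu)=\Lambda'(\omega_0)$. If $\supp a$ is small, the only solution is $(0,0,\omega_0)$. There the Hessian is the nondegenerate matrix $\lambda_0q''\oplus\Lambda''(\omega_0)$, and the limiting amplitude is $h_{\omega_0}(0)>0$. For nearby parameters there is still exactly one critical point, with the same properties. Large $|u|$ contribute negligibly, because $|\partial_u\Psi|\gtrsim|u|$ there. Stationary phase in four variables now gives $|F_R(\calL)f(g)|\ge cR^{-3}$, uniformly on our set of measure $cR^6$.

This proves the lower bound. Since $\norm{F_R}_{H^s,\sloc}\lesssim R^s$, the estimate \eqref{strong} forces $s\ge6/p-3$ for all $p\in(1,2]$.
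\end{proof}

\subsection{Complex-time heat kernels on $N_{4,2}$}

Split a skew-symmetric $4\times4$ matrix into its self-dual and anti-self-dual parts, $\mu=\mu_++\mu_-$. These commute and range over two three-dimensional spaces. We choose Euclidean coordinates on these spaces so that $\mu_\pm^2=-r_\pm^2I$ with $r_\pm=|\mu_\pm|$, and write $z=(z_+,z_-)\in\R^3\times\R^3$ in the dual coordinates. The singular values of $\mu$ are $b$ and $|\beta|$, each counted twice, where
\[
b=r_++r_-,\qquad\beta=r_+-r_- .
\]
Let $x=x'+x''$ be the corresponding splitting into two orthogonal planes. Mehler's formula \cite{Cyg}, continued analytically to $\Re\tau>0$, reads
\begin{equation}\label{mehler}
\widehat p_\tau(x,\mu)=\frac1{16\pi^2}\frac b{\sinh\tau b}\frac\beta{\sinh\tau\beta}\,e^{-(A|x'|^2+B|x''|^2)/4},
\qquad A=b\coth\tau b,\quad B=\beta\coth\tau\beta .
\end{equation}
Fix a nonzero $a\in C_c^\infty((1,2))$ with $a\ge0$, and write $\rho=|x|$. For a large power of two $R$ and integers $t\in[R,2R)$, define $v_t\in\Sch(G)$ by
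\[
\widehat v_t(x,\mu)=\frac{a(\rho/t)\,a(b)\,a(t\beta)}{r_+r_-}\exp\Bigl(-itb+\frac i4\rho^2\beta\cot t\beta\Bigr).
\]
On the support, $r_\pm\asymp1$.

\begin{lemma}\label{LemTest}
For large $R$ one has $\Re\bigl(i\int_Gp_{1+it}\,\overline{v_t}\bigr)\ge c$ for each $t$, and $\sum_t|v_t|\le CR^{-11/2}$ on $G$.
\end{lemma}
\begin{proof}
Let $\tau=1+it$ and $u=t\beta\in(1,2)$. On a sphere in $\R^4$, the ratio $|x'|^2/\rho^2$ is uniformly distributed on $[0,1]$. So the spherical mean of the exponential in \eqref{mehler} is
\[
\frac{4\,(e^{-\rho^2B/4}-e^{-\rho^2A/4})}{\rho^2(A-B)} .
\]
On $\supp\widehat v_t$ we have $\Re A\ge b\tanh b\ge c$ and $|A|\le C$. Taylor expansion at $iu$ gives
\[
B=-i\beta\cot u+\frac{\beta^2}{\sin^2u}+O(t^{-3}),\qquad\sinh\tau\beta=i\sin u+O(t^{-1}).
\]
Since $\widehat v_t$ is radial in $x$, the spherical mean of $i\,\widehat p_\tau\overline{\widehat v_t}$ equals
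\[
\frac{a(\rho/t)a(b)a(u)}{4\pi^2r_+r_-}\cdot\frac\beta{\rho^2\sin u}\,e^{-\rho^2\beta^2/(4\sin^2u)}\cdot\frac{2e^{-b}}{1+e^{-2\tau b}}\,\bigl(1+O(t^{-1})\bigr).
\]
As $\rho\beta\asymp1$ and $|e^{-2\tau b}|\le e^{-2}$, its real part is at least $ct^{-3}a(\rho/t)a(b)a(t\beta)$. Integration in $x$ contributes $t^4$, and integration in $\mu$ contributes $t^{-1}$. Plancherel's theorem in $z$ gives the first assertion.

For the second, put $s_\pm=|z_\pm|$. Radial Fourier inversion in each copy of $\R^3$ yields
\begin{equation}\label{radial}
v_t(x,z)=\mathrm{const}\cdot\frac{a(\rho/t)}{s_+s_-}\sum_{\varepsilon_+,\varepsilon_-=\pm1}\varepsilon_+\varepsilon_-V_t(\varepsilon_+s_+,\varepsilon_-s_-),
\end{equation}
where
\begin{align*}
V_t(\sigma)&=\iint a(b)a(t\beta)\,e^{-itb+\frac i4\rho^2\beta\cot t\beta}\,e^{i(r_+\sigma_++r_-\sigma_-)}\dd b\dd\beta\\
&=\widehat a\Bigl(t-\frac{\sigma_++\sigma_-}2\Bigr)\,\frac1t\int a(u)\exp\Bigl(it\Bigl[\frac{\rho^2}{4t^2}u\cot u+\frac{\sigma_+-\sigma_-}{2t^2}u\Bigr]\Bigr)\dd u .
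\end{align*}
On $(0,\pi)$ we have $u\cot u=1-\sum_{k\ge1}c_ku^{2k}$ with $c_k>0$. Its first two derivatives are therefore strictly negative on $[1,2]$. By van der Corput's lemma, the last integral is $O(R^{-1/2})$. Since $\widehat a$ decays rapidly, $\sum_ta(\rho/t)|V_t(\sigma)|\lesssim R^{-3/2}$. This proves the assertion where $\min s_\pm\ge c_0R^2$, for any fixed $c_0>0$.

Now suppose that $\min|\sigma_\pm|\le c_0R^2$. If $|\sigma_+-\sigma_-|\le4c_0R^2$ and $c_0$ is small, the derivative of the phase in brackets is bounded away from zero. Otherwise $|\sigma_++\sigma_-|\ge2c_0R^2$, and the argument of $\widehat a$ has size $\gtrsim R^2$. In both cases $V_t(\sigma)=O(R^{-N})$ for every $N$. The same holds for $\partial_{\sigma_+}\partial_{\sigma_-}V_t$, which is a sum of two products of the same form. The sum in \eqref{radial} is the integral of this derivative over $[-s_+,s_+]\times[-s_-,s_-]$. Hence $v_t=O(R^{-N})$ where $\min s_\pm\le c_0R^2$.
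\end{proof}

\begin{proposition}\label{PropFree}
On $N_{4,2}$ one has $\varsigma(\calL)\ge6$.
\end{proposition}
\begin{proof}
Choose Rudin--Shapiro signs $\varepsilon_t$, $R\le t<2R$, so that $|\sum_t\varepsilon_te^{it\gamma}|\le\sqrt{2R}$ for all real $\gamma$ \cite{Rud}. Put
\[
F_\gamma(E)=e^{-E/2}\sum_t\varepsilon_te^{it(\gamma-E)},\qquad v^\gamma=\sum_t\varepsilon_te^{it\gamma}v_t .
\]
Bernstein's inequality gives $|E^jF_\gamma^{(j)}(E)|\lesssim R^{j+1/2}$ for $E\ge0$. By interpolation, $\norm{F_\gamma}_{H^s,\sloc}\lesssim R^{s+1/2}$. Also $\norm{v^\gamma}_\infty\lesssim R^{-11/2}$ by Lemma~\ref{LemTest}, and $\norm{v^\gamma}_2\le\sum_t\norm{v_t}_2\lesssim R^{5/2}$. Hence $\norm{v^\gamma}_{p'}\lesssim R^{-11/2+16/p'}$ for $1<p\le2$.

We have $F_\gamma(\calL)p_{1/2}=\sum_t\varepsilon_te^{it\gamma}p_{1+it}$. If \eqref{strong} holds, then Lemma~\ref{LemTest} gives
\[
cR\le\Bigl|\sum_t\int_Gp_{1+it}\overline{v_t}\Bigr|
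=\Bigl|\frac1{2\pi}\int_0^{2\pi}\!\!\int_G\bigl(F_\gamma(\calL)p_{1/2}\bigr)\overline{v^\gamma}\dd g\dd\gamma\Bigr|
\le C_pR^{s-5+16/p'}.
\]
Let $R\to\infty$ and then $p\to1$.
\end{proof}

\section{Failure at the endpoint}\label{Sec5}

In this section $G$ is an arbitrary stratified group. Consider the points joined to the identity by a unique minimizing geodesic, which is strictly normal and along which the endpoints are not conjugate. They form an open dense set by Agrachev's theorem \cite{Agr}. At each such point, Ben Arous's expansion \cite{BA}, as stated in \cite[Section 3]{BBN}, gives
\begin{equation}\label{BA}
\lim_{\tau\to0^+}\tau^{d/2}e^{|g|^2/(4\tau)}p_\tau(g)>0 .
\end{equation}
Let $\Gamma$ be the set of these points with $1<|g|<2$. It has finite positive measure. We show that the endpoint estimate would make the wave kernel too regular in time for \eqref{BA} to hold on $\Gamma$.

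\begin{proof}[Proof of Theorem~\ref{ThmB}]
Assume \eqref{weak} with $s=d/2$. For $\phi\in\Sch(\R)$ write
\[
\mathcal C\phi(E)=\int\phi(t)\cos(t\sqrt E)\dd t .
\]
This defines a continuous map into $\Sch([0,\infty))$. Fix $\kappa\in C_c^\infty((0,4))$ equal to one on $[\frac12,3]$, and put $F_k=\mathcal C(\kappa(t)e^{ikt})$ for $k\in\mathbb Z$.

\emph{Step 1: Random multipliers.} Let $F=\sum_{|k|\le M}\varepsilon_k\br k^{-d/2}F_k$, with $\varepsilon_k=\pm1$. Since $2F_k(\lambda^2)=\widehat\kappa(\lambda-k)+\widehat\kappa(-\lambda-k)$, we have
\begin{equation}\label{rough}
\bigl|\partial_\lambda^j[F(\lambda^2)]\bigr|\le C_j\br\lambda^{-d/2}\qquad(j\ge0),
\end{equation}
uniformly in $M$ and in the signs. Hence $\norm{\chi F(r^2\cdot)}_{H^j}\lesssim\br r^{j-d/2}$ for $r>0$. Interpolation between $j=0$ and $j=d$ gives $\norm F_{H^{d/2},\sloc}\le C$.

Apply \eqref{weak} to $p_\tau$ and let $\tau\to0$. This gives $\norm{K_F}_{L^{1,\infty}}\le C$, and therefore $\int_\Gamma|K_F|^{1/2}\le C$. Average over the signs with Khintchine's inequality, and let $M\to\infty$:
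\[
\int_\Gamma\Bigl(\sum_k\br k^{-d}|K_{F_k}(g)|^2\Bigr)^{1/4}\dd g<\infty .
\]
Fix $g\in\Gamma$ at which the series converges, and put $r=|g|$.

\emph{Step 2: The wave kernel at $g$.} The formula $\langle W,\phi\rangle=K_{\mathcal C\phi}(g)$ defines an even tempered distribution $W$ on $\R$. By finite propagation speed, $W$ vanishes on $(-r,r)$. The distribution $\kappa W$ has compact support in $(0,2\pi)$, and its Fourier coefficients are, up to normalization and order, the numbers $K_{F_k}(g)$. By Step~1, $\kappa W\in H^{-d/2}(\R)$.

\emph{Step 3: Comparison with the heat kernel.} We have $p_\tau(g)=(4\pi\tau)^{-1/2}\langle W,e^{-t^2/(4\tau)}\rangle$. The tempered distribution $(1-\kappa(t)-\kappa(-t))W$ is supported in $\{|t|\ge3\}$. Thus, as $\tau\to0$,
\[
p_\tau(g)=(\pi\tau)^{-1/2}\langle\kappa W,e^{-t^2/(4\tau)}\rangle+O(e^{-2/\tau}).
\]
Let $\iota$ be smooth, with $\iota=0$ on $(-\infty,-2]$ and $\iota=1$ on $[-1,\infty)$. Define $\phi_\tau$ by
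\[
\phi_\tau(r+\tau u)=\tau^{(d-1)/2}\iota(u)\,e^{-ru/2-\tau u^2/4}.
\]
Since $\supp\kappa W\subset[r,\infty)$ and $r<2$,
\[
\tau^{d/2}e^{r^2/(4\tau)}p_\tau(g)=\pi^{-1/2}\langle\kappa W,\phi_\tau\rangle+o(1).
\]
The functions $\iota(u)e^{-ru/2-\tau u^2/4}$, $0<\tau\le1$, are bounded in $\Sch(\R)$. By scaling, $\norm{\phi_\tau}_{H^{d/2}}\le C$ and $\norm{\phi_\tau}_2\le C\tau^{d/2}$. So $\phi_\tau\to0$ weakly in $H^{d/2}$, and the right side tends to zero by Step~2. This contradicts \eqref{BA}.
\end{proof}

\begin{remark}
The proof uses only multipliers satisfying \eqref{rough}. On the Engel group it therefore shows more than was asked in \cite{HY}: even the classical Mihlin norm $\max_{0\le j\le2}\sup_{E>0}|E^jF^{(j)}(E)|$ does not control the weak type $(1,1)$ norm of $F(\calL)$.
\end{remark}

\section{The multiplier theorems and sharpness}\label{Sec6}

The passage from kernel bounds to multiplier theorems is standard; compare \cite[Theorem 4.6]{MarJ} and \cite[Section 6]{HY}. We recall the argument.

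\begin{proposition}\label{PropCZ}
For the groups of Theorem~\ref{ThmE}, \eqref{weak} and \eqref{strong} hold whenever $s>d_*/2$.
\end{proposition}
\begin{proof}
Let $\norm F_{H^s,\sloc}=1$. Since $s>1/2$ and the spectrum is absolutely continuous, we may assume that $F$ is continuous and $O(1)$ on $(0,\infty)$. A dyadic partition of unity gives $F=\sum_{j\in\mathbb Z}F_j(2^{-2j}\cdot)$ on $(0,\infty)$, where the $F_j$ are bounded in $H^s$ and supported in a fixed compact subinterval. By mollification, \eqref{kernel} applies to each $F_j$. Moreover $K_{F_j}=K_\psi*K_{F_j}$ for a fixed cutoff $\psi$, so
\[
\norm{K_{F_j}(h^{-1}\cdot)-K_{F_j}}_1\lesssim\norm{K_\psi(h^{-1}\cdot)-K_\psi}_1\lesssim|h|,\qquad h\in G.
\]
After rescaling, these two bounds show that the kernel $k_j$ of $F_j(2^{-2j}\calL)$ satisfies
\[
\int_{|g|>2|h|}|k_j(h^{-1}g)-k_j(g)|\dd g\lesssim\min\{2^j|h|,(2^j|h|)^{-\delta}\}.
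\]
The right side is summable in $j$, uniformly in $h$. The partial sums of $\sum_jF_j(2^{-2j}\calL)$ are uniformly bounded on $L^2$, so they are uniformly of weak type $(1,1)$ by Calder\'on--Zygmund theory \cite[Chapter III]{CW}. They converge strongly to $F(\calL)$ on $L^2$, and Fatou's lemma gives \eqref{weak}. Interpolation and duality give \eqref{strong}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{ThmA} and~\ref{ThmC}]
Proposition~\ref{PropCZ} gives the positive statements, since $d_*$ equals $d$, $6$ and $12$ in the respective cases. By Theorem~\ref{ThmB}, \eqref{weak} fails at $s=d/2$, and hence for all smaller $s$. The lower bounds for $\varsigma(\calL)$ are \eqref{general} and Propositions~\ref{PropCartan} and~\ref{PropFree}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorD}]
In step at most two, the result follows from \cite{Hor}, \cite[Theorem 2]{MMnew} and \eqref{general}. In higher step, the layer dimensions are $(2,1,1)$, $(3,1,1)$, $(2,1,1,1)$ or $(2,1,2)$. The last case is the Cartan group.

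In the other cases write $V_2=\R Z$. As $\dim V_3=1$, the space $\fa_0=\{Y\in V_1:[Y,Z]=0\}$ has codimension one in $V_1$. Pick $X\in V_1\setminus\fa_0$, so that $[X,Z]$ spans $V_3$. For $Y,Y'\in\fa_0$, the Jacobi identity gives $[X,[Y,Y']]=0$ and $[Y,[X,Z]]=0$. The first identity forces $[Y,Y']=0$, and the second says that $[\fa_0,V_3]=0$. Since the step is at most four, $\fa_0\oplus[\fg,\fg]$ is an abelian ideal of codimension one, and Theorem~\ref{ThmA} applies.
\end{proof}

\end{document}
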